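# Sharp stability for the fractional Calderón problem: one measurement is as good as all

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the optimal stability rates for the fractional Calderón problem, in every dimension and for every $0<s<1$. For potentials with $\alpha$ derivatives, the optimal modulus of continuity is $|\log\varepsilon|^{-\alpha}$. For piecewise polynomial potentials on $N$ cells, the optimal Lipschitz constant is $\exp(\Theta(N^{1/n}))$. Both rates are attained by one arbitrary nonzero exterior source, and in the second case $O(N)$ point values of the response suffice. Neither rate improves when the entire Dirichlet-to-Neumann map is known. The main tool is a new Carleman estimate, which gives a doubling inequality up to the boundary for bounded potentials.

## 1. Introduction

Let $n\ge1$ and $0<s<1$. Let $\Omega\subset\mathbb R^n$ be a bounded Lipschitz open set, and let $\widetilde H^s(\Omega)$ be the closure of $C_c^\infty(\Omega)$ in $H^s(\mathbb R^n)$. Potentials and solutions are real. We consider

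$$((-\Delta)^s+q)u=0\ \text{ in }\Omega,\qquad u-f\in\widetilde H^s(\Omega).\tag{1}$$

If $0$ is not a Dirichlet eigenvalue, the Dirichlet-to-Neumann map is defined by $\langle\Lambda_qf,g\rangle=\langle(-\Delta)^su,g\rangle+\int_\Omega qug$. We write $\|\cdot\|_*$ for the norm of a bilinear form on $H^s(\mathbb R^n)$. Thus $\|\Lambda_{q_1}-\Lambda_{q_2}\|_*$ accounts for all measurements in the whole exterior.

### 1.1. Previous results

**Uniqueness** is due to Ghosh, Salo and Uhlmann [GSU]. One measurement suffices if $q$ is continuous, or if $q$ is bounded and $s\ge1/4$ [GRSU]. The same restriction on $s$ appears in the recent work [HL2].

**Logarithmic stability**, with modulus $|\log\varepsilon|^{-\sigma}$ for an unspecified $\sigma>0$, is due to Rüland and Salo [RS1]. Rüland [R2] proved it for one measurement and compactly supported $C^{0,s}$ potentials. Her exponent depends on the source, the support and the a priori bounds. A logarithm is necessary [RS2]. Baers, Covi and Rüland [BCR] showed, in $L^{n/2s}$-based spaces, that with $\alpha$ derivatives the exponent is at most $\alpha(2+1/n)$.

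**Lipschitz stability** on $N$-dimensional spaces is due to Rüland and Sincich [RSi]. They use $N$ sources that depend on the unknown potential. For piecewise constants they obtain a constant $\exp(CN^\mu)$ with $\mu$ unspecified, and the lower bound $\exp(cN^{1/(2n-1)})$. Harrach and Lin [HL1] made the sources independent of the potential, without a rate for the constant. In [HL2] they proved uniqueness from $2N+1$ point values when the source and the potentials are nonnegative.

**Strong unique continuation** at interior points was recently proved for all $s$ and critical potentials by Prasad [P]. At boundary points of $C^{1,1}$ domains it was proved for weakly differentiable potentials by De Luca, Felli and Vita [DFV].

### 1.2. New results

We assume that $\partial\Omega$ is covered by finitely many charts in which, after a rigid motion, $\Omega=\{x_n>\gamma(x')\}$, where $\gamma$ is Lipschitz and

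$$\gamma((1-\theta)x'+\theta y')\le(1-\theta)\gamma(x')+\theta\gamma(y')+C_0\theta|x'-y'|^{1+\eta_0},\qquad 0\le\theta\le1,\tag{2}$$

for some $\eta_0\in(0,1]$. All convex domains and all $C^{1,\eta_0}$ domains qualify.

Let $W_1,W_2$ be nonempty bounded open sets whose closures do not meet $\overline\Omega$. Assume

$$\|q_1\|_\infty,\ \|q_2\|_\infty\le M,\qquad f\in\widetilde H^s(W_1),\qquad \|f\|_{L^2}=1,\qquad \|f\|_{H^s}\le M.$$

Let $u_1,u_2$ be any solutions of (1) with potentials $q_1,q_2$ and the same source $f$. We make no spectral assumption. Constants may depend on $n,s,\Omega,W_1,W_2,M$, and on the parameters $\alpha,A,d$ when these occur.

Fix a sufficiently small closed cube $Q\subset W_2$. Let $\Gamma_k$ be the uniform grid of $(k+1)^n$ points in $Q$. For $w\in\widetilde H^s(\Omega)$, put

$$\mathcal N_k(w)=\min\Big\{\|(-\Delta)^sw\|_{H^{-s}(W_2)},\ \max_{\Gamma_k}|(-\Delta)^sw|\Big\}.$$

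Set

$$h=q_1-q_2,\qquad \varepsilon=\|(-\Delta)^s(u_1-u_2)\|_{H^{-s}(W_2)},\qquad \varepsilon_k=\mathcal N_k(u_1-u_2).$$

Then $\varepsilon_k\le\varepsilon$, and $\varepsilon\le M\|\Lambda_{q_1}-\Lambda_{q_2}\|_*$ when these maps exist. Finally, let

$$\operatorname{osc}_p(h,r)=\sup_{|y|\le r}\|h(\cdot+y)-h\|_{L^p(\Omega\cap(\Omega-y))}.$$

**Theorem 1.** There are $C,k_0$ such that, for $2\le p\le\infty$ and all integers $k\ge k_0$,

$$\|h\|_{L^p(\Omega)}\le C\operatorname{osc}_p(h,C/k)+e^{Ck}\varepsilon_k .$$

Since $\operatorname{osc}_2(h,r)\to0$ as $r\to0$, one measurement determines a bounded potential for every $s\in(0,1)$.

**Theorem 2 (the sharp logarithmic exponent).** Let $\alpha>0$. Let $(Y,p)$ be $(C^\alpha(\overline\Omega),\infty)$ or $(H^\alpha(\Omega),2)$.

(a) If $\|h\|_Y\le M$ and $\varepsilon\le\frac12$, then $\|h\|_{L^p}\le C|\log\varepsilon|^{-\alpha}$.

(b) For every sufficiently small $\epsilon>0$ there is a real $q$, compactly supported in $\Omega$, with

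$$\|2q\|_Y\le M,\qquad \|\Lambda_q-\Lambda_{-q}\|_*\le\epsilon,\qquad \|q\|_{L^p}\ge c|\log\epsilon|^{-\alpha}.$$

Call a measurable partition of $\Omega$ into $N$ cells *$A$-regular* if each cell has diameter at most $AN^{-1/n}$ and contains a ball of radius $A^{-1}N^{-1/n}$.

**Theorem 3 (the sharp growth of the Lipschitz constant).**

(a) There is $C_1$ with the following property. If $h$ is a polynomial of degree at most $d$ on each cell of some $A$-regular partition, then

$$\|h\|_\infty\le e^{CN^{1/n}}\varepsilon_k,\qquad k=\lceil C_1N^{1/n}\rceil .$$

(b) For every $A$-regular partition with $N$ sufficiently large, there are arbitrarily small piecewise constant $q\ne0$ with

$$\|q\|_\infty\ge e^{cN^{1/n}}\|\Lambda_q-\Lambda_0\|_* .$$

Part (a) uses $O(N)$ real numbers. The source and the sample points are independent of the potentials and of the partition. By invariance of domain, fewer than $N$ numbers cannot suffice.

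The proofs rest on the following result. Write $\bar u(x,r)=\big(r^{-n}\int_{B_r(x)}u^2\big)^{1/2}$. Fix $\chi_0\in C_c^\infty(B_2;[0,1])$ equal to $1$ on $B_1$, and set $\chi_{x,r}=\chi_0((\cdot-x)/r)$.

**Theorem 4 (doubling up to the boundary).** Let $u\not\equiv0$ solve (1), where $\|q\|_\infty\le M$, $f\in\widetilde H^s(W_1)$ and $\|f\|_{H^s}\le M\|u\|_{L^2(\mathbb R^n)}$. There are $C,\nu,r_0>0$ such that, for all $x\in\overline\Omega$ and $0<r\le r_0$,

$$|u(y)|\le C(1+|y-x|/r)^\nu\,\bar u(x,r)\quad\text{for a.e. }y\in\Omega,\tag{3}$$

$$r^\nu\|u\|_{L^2(\mathbb R^n)}\le C\bar u(x,r),\qquad \|\chi_{x,r}u\|_{\dot H^s}\le Cr^{n/2-s}\,\bar u(x,r).\tag{4}$$

We also find the optimal exponent in the quantitative Runge theorem of [RS1], on which [RSi] is based.

**Theorem 5.** Suppose that $0$ is not a Dirichlet eigenvalue for $q\in L^\infty(\Omega)$. For $v\in\widetilde H^s(\Omega)$ and $0<\epsilon<1$ there is $f\in\widetilde H^s(W_2)$ whose solution $u_f$ of (1) satisfies

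$$\|u_f-v\|_{L^2(\Omega)}\le\epsilon\|v\|_{H^s},\qquad \|f\|_{H^s}\le\exp(C_q\epsilon^{-1/s})\|v\|_{H^s}.$$

The exponent $1/s$ cannot be lowered, even for $q=0$.

### 1.3. Method

The data control the frequencies $|\xi|\lesssim k$ of $u_1-u_2$ at cost $e^{Ck}$ (§2). The remainder is exponentially small, so the estimate can be localized with polynomial weights (§3). Doubling then shows that the zeros of $u_2$ cause no loss in the rate (§6).

The use of doubling for coefficient stability follows [ASV, R2]. The new feature of our Carleman weight (§4) is a thin convex layer along the boundary of the extension half-space. It gives a boundary gain like that of the weights in [LR]. However, its normal derivative vanishes on the boundary, so it is compatible with mixed boundary conditions.

We also use approximate star-shapedness as in [AE], an elliptic splitting as in [GRSU], and Bakri's way of deriving doubling from a Carleman estimate [Ba]. The proof of Theorem 2(b) combines oscillating potentials, as in [Ma], with a parity cancellation and complex scaling.

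## 2. Recovering low frequencies

In §§2–3, $\|\cdot\|$ is the $L^2(\mathbb R^n)$ norm, and $P_\lambda$ is the Fourier projection to $|\xi|\le\lambda$.

**Lemma 6.** There is $c_1\in(0,1)$ such that, whenever $\lambda=c_1k\ge1$ and $w\in\widetilde H^s(\Omega)$,

$$\|P_\lambda w\|\le e^{Ck}\mathcal N_k(w)+Ce^{-\lambda}\|w\|.$$

*Proof.* We use the classical two-constants theorem in the following form. Let $\mathcal O\subset\mathbb C^n$ be a domain containing $Q$, and let $\mathcal K\subset\mathcal O$ be compact. Then there is $\theta\in(0,1)$ such that $\sup_{\mathcal K}|G|\le(\sup_Q|G|)^\theta$ for all holomorphic $G$ with $|G|\le1$ on $\mathcal O$. Below, $\theta$ may decrease from line to line, but it never depends on $w$ or $\lambda$.

Normalize $\|w\|=1$ and let $\kappa=n/2+s$. On $W_2$, the function $(-\Delta)^sw$ is a nonzero constant multiple of

$$g(x)=\int w(y)|x-y|^{-2\kappa}dy.$$

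This function is holomorphic and bounded by $C$ in a fixed complex neighbourhood of $\overline{W_2}$. Put $\delta=\sup_Q|g|$.

*Step 1: moments.* The two-constants theorem and Cauchy's estimates give $|\Delta^jg|\le C^{j+1}(2j)!\,\delta^\theta$ on $Q$. With rising factorials,

$$\Delta^j|x|^{-2\kappa}=4^j(\kappa)_j(1+s)_j|x|^{-2\kappa-2j},\qquad 4^j(\kappa)_j(1+s)_j\ge4^j(\tfrac12)_j\,j!=(2j)!.$$

Hence

$$\Big|\int w(y)|x-y|^{-2\kappa-2j}dy\Big|\le C^{j+1}\delta^\theta,\qquad x\in Q.\tag{5}$$

*Step 2: Gaussians.* Choose $R\ge2$ with $|x-y|^{-2}\in[R^{-1},R]$ on $Q\times\overline\Omega$. The functions $\zeta^{-\kappa}e^{-\lambda/\zeta}$ are holomorphic on the disc $|\zeta-R|\le R-\frac1{2R}$, and bounded there uniformly in $\lambda\ge1$. Their Taylor polynomials of degree $j$ at $R$ therefore approximate them on $[R^{-1},R]$ within $Ce^{-cj}$. The absolute values of the monomial coefficients of these polynomials sum to at most $C^{j+1}$.

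Substitute $\zeta=|x-y|^{-2}$ and use (5). The function

$$G(x)=\int e^{-\lambda|x-y|^2}w(y)\,dy$$

then satisfies $|G|\le C^{j+1}\delta^\theta+Ce^{-cj}$ on $Q$. Optimizing in $j$ gives $\sup_Q|G|\le C\delta^\theta$.

Now $G$ is entire, and $|G|\le Ce^\lambda$ for $|\operatorname{Im}x|<1$. Therefore $|G(x)|\le Ce^\lambda\delta^\theta$ at real points with $\operatorname{dist}(x,\Omega)\le2$. At all other real points, $|G(x)|\le Ce^{-3\lambda}e^{-\operatorname{dist}(x,\Omega)^2/4}$. Since $\widehat G=(\pi/\lambda)^{n/2}e^{-|\xi|^2/4\lambda}\widehat w$, Young's inequality gives

$$\|P_\lambda w\|\le Ce^\lambda\|G\|\le C(e^{2\lambda}\delta^\theta+e^{-2\lambda})\le e^{C_2\lambda}\delta+Ce^{-\lambda}.\tag{6}$$

*Step 3: the data.* We claim that

$$\delta\le e^{Ck}\mathcal N_k(w)+Ce^{-k}.$$

If $Q$ is small enough, the Taylor polynomial of $g$ of degree $k$ at the centre of $Q$ approximates $g$ on $Q$ within $C(2^ne)^{-k}$. The $j$-th Lagrange polynomial for the nodes $0,\dots,k$ is bounded by $\binom kj$ on $[0,k]$. So a polynomial of degree $k$ is bounded on $Q$ by $2^{nk}$ times its maximum modulus on $\Gamma_k$. Thus $\delta\le2^{nk}\max_{\Gamma_k}|g|+Ce^{-k}$.

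Also, Sobolev embedding and interpolation between $H^{-s}$ and $H^{2n+s}$ give

$$\delta\le C\|g\|_{H^{-s}(W_2)}^{1/2}\le e^k\|g\|_{H^{-s}(W_2)}+Ce^{-k}.$$

This proves the claim. Insert it in (6) and take $c_1=(C_2+1)^{-1}$. ∎

## 3. A localized estimate for the source

For $x\in\overline\Omega$, $0<r\le1$ and a fixed $\nu'\ge0$, put

$$\beta(y)=\max\{1,|y-x|/(3r)\}^{-\nu'}.$$

Functions on $\Omega$ are extended by zero.

**Lemma 7.** There are $L_0$ and $C$, depending also on $\nu'$, with the following property. Let $kr\ge L_0$. Let $w\in\widetilde H^s(\Omega)$ solve $((-\Delta)^s+q)w=g$ in $\Omega$, with $g\in L^2(\Omega)$ and $\|q\|_\infty\le M$. Put

$$\mathcal R=Ck^{-s}\|\beta g\|+e^{Ck}\mathcal N_k(w).$$

Then $\|\beta w\|_{H^s}\le\mathcal R$. Moreover, every $\phi\in\widetilde H^s(\Omega)$ supported in $B_{2r}(x)$ satisfies

$$\Big|\int g\phi\Big|\le\mathcal R\,\big(\|\phi\|_{\dot H^s}+r^{-s}\|\phi\|\big).\tag{7}$$

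*Proof.* Fix a smooth, positive, even function $\mathfrak a$ with $\mathfrak a(\xi)=|\xi|^{2s}$ for $|\xi|\ge1$. Let $T_\lambda$ be the Fourier multiplier with symbol $\lambda^{2s}\mathfrak a(\xi/\lambda)$. Then

$$\|v\|_\lambda^2:=\langle T_\lambda v,v\rangle\asymp\|v\|_{\dot H^s}^2+\lambda^{2s}\|v\|^2,\qquad \|(T_\lambda-(-\Delta)^s)v\|\le C\lambda^{2s}\|P_\lambda v\|.$$

Away from the origin, its kernel satisfies $|J_\lambda(y)|\le C_j|y|^{-n-2s}(1+\lambda|y|)^{-j}$ for every $j$.

Take $\lambda=c_1k$, with $\lambda r\ge1$. The operator $T_\lambda$ is $(-\Delta)^s$ plus convolution with a bounded even function. The Gagliardo formula therefore gives

$$\langle T_\lambda w,\beta^2w\rangle-\|\beta w\|_\lambda^2=\tfrac12\iint J_\lambda(y-y')(\beta(y)-\beta(y'))^2w(y)w(y')\,dy\,dy'.$$

With $\varrho=|y-y'|/r$ we have $(\beta(y)-\beta(y'))^2\le C\varrho^2(1+\varrho)^{\nu'}\beta(y)\beta(y')$. So the right side has modulus at most $C\lambda^{2s}(\lambda r)^{-2}\|\beta w\|^2$. Testing the equation with $\beta^2w$ yields

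$$\|\beta w\|_\lambda^2\le\big(M+C\lambda^{2s}(\lambda r)^{-2}\big)\|\beta w\|^2+\big(\|\beta g\|+C\lambda^{2s}\|P_\lambda w\|\big)\|\beta w\|.$$

On $\Omega$ we have $\beta\ge c\lambda^{-\nu'}$. Hence Lemma 6 gives

$$\|P_\lambda w\|\le e^{Ck}\mathcal N_k(w)+C\lambda^{\nu'}e^{-\lambda}\|\beta w\|.\tag{8}$$

If $L_0$ is large, then both $\lambda r$ and $\lambda$ are large, and all terms quadratic in $\|\beta w\|$ can be absorbed. Thus $\|\beta w\|_\lambda\le\mathcal R$. This implies the first assertion.

For (7), write

$$\int g\phi=\langle T_{1/r}(\beta w),\phi\rangle+\langle T_{1/r}((1-\beta)w),\phi\rangle+\langle((-\Delta)^s-T_{1/r})w,\phi\rangle+\int qw\phi .$$

The first term is at most $C\|\beta w\|_\lambda\|\phi\|_{1/r}$. Since $\beta=1$ on $B_{3r}(x)$ and $J_{1/r}$ decays rapidly, the second and fourth terms are at most $Cr^{-2s}\|\beta w\|\|\phi\|$. The third is at most $Cr^{-2s}\|P_\lambda w\|\|\phi\|$. Now use (8) and $r^{-1}\le\lambda$, and enlarge $C$. ∎

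## 4. A Carleman estimate with a boundary layer

### 4.1. Notation

Let $a=1-2s$, $X=(x,t)\in\mathbb R^{n+1}_+$ and $d\mu=t^a\,dx\,dt$. Let $\mathcal H$ consist of the functions in $H^1(\mathbb R^{n+1}_+,\mu)$ with bounded support whose trace on $t=0$ vanishes a.e. outside $\Omega$.

The fundamental theorem of calculus and Cauchy–Schwarz give the one-dimensional inequality

$$\delta^{2-2s}\sup_{[0,\delta]}v^2\le C\delta^2\int_0^{2\delta}|v'|^2z^a\,dz+C\int_\delta^{2\delta}v^2z^a\,dz.\tag{9}$$

Fix a point of $\overline\Omega$ and translate it to the origin. Let $R_0<\min\{1,\operatorname{dist}(\Omega,W_1)\}$ be small. Then either $\overline B_{R_0}\subset\Omega$, or $B_{2R_0}$ lies in a boundary chart. In the second case we use the axes of that chart. All constants below are independent of the chosen point.

Write $X=e^{-\rho}\omega$ with $\omega\in S^n_+$, and let $z=\omega_{n+1}$. The symbols $D$, $D^2$ and the dot product refer to the cylinder metric $d\rho^2+d\omega^2$. Set

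$$dm=|X|^{-2}d\mu=e^{-(n-2s)\rho}z^a\,d\rho\,d\omega,\qquad dm'=|x|^{-2s}dx.$$

In §§4–5, $\|\cdot\|$ is the $L^2(m)$ norm and $\|\cdot\|_\partial$ is the $L^2(m')$ norm of the trace. Integrals without a stated measure are taken against $m$. Note that $\int|Dv|^2dm=\int|\nabla v|^2d\mu$.

In the coordinates $\omega=(\sqrt{1-z^2}\,\omega',z)$ we have

$$d\omega=(1-z^2)^{n/2-1}dz\,d\omega',\qquad Dz\cdot Dv=(1-z^2)v_z.$$

The Laplacian associated with $m$ is

$$\mathcal L=|X|^2t^{-a}\nabla\cdot t^a\nabla=\partial_\rho^2-(n-2s)\partial_\rho+\Delta_{S^n}+az^{-1}Dz\cdot D.$$

If $\psi$ is smooth off the origin and even in $t$, then so is $\mathcal L\psi$, and $t^a\psi_t$ vanishes on $t=0$. Integration by parts against such a $\psi$ produces no boundary term. In particular, for supports away from the origin,

$$\int D(\psi V)\cdot D\Phi=\int DV\cdot D(\psi\Phi)-\int(2D\psi\cdot DV+V\mathcal L\psi)\Phi.\tag{10}$$

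Let $\mathcal H_r$ consist of the elements of $\mathcal H$ supported in $\{r\le|X|\le R_0\}$. Let $\mathcal D_r$ consist of those $V\in\mathcal H_r$ for which $\mathcal LV\in L^2(m)$ and

$$\int DV\cdot D\Phi=-\int(\mathcal LV)\Phi\qquad\text{for all }\Phi\in\mathcal H.$$

This encodes a Neumann condition on $\Omega$ and a Dirichlet condition outside $\Omega$. By (10), $\mathcal D_r$ is stable under multiplication by smooth even functions.

### 4.2. The estimate

Fix $\eta=\min\{s,\eta_0/2\}$. For $b,K,\tau\ge1$, define

$$\sigma=\tau e^{-\eta\rho},\qquad \ell=\sigma z,\qquad F=F(\ell)=\sqrt{b^2+\ell^2},\qquad \varphi=\tau\rho+\sigma(K+\omega_n)+F.$$

The weight $\varphi$ is smooth off the origin and even in $t$. We require $(K+3)R_0^\eta\le1/10$. On $|X|\le R_0$ this gives

$$|D\varphi-\tau\partial_\rho|\le(K+3)\sigma\le\tau/10,\qquad |\varphi-\tau\rho|\le b+\tau/10.\tag{11}$$

Put $\varpi=\big(|X|^\eta+\mathbf 1_{\{|X|\le16r\}}\big)^{1/2}$.

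**Proposition 8.** One can choose $b,K,R_0,\tau_0,C$ so that, for all $\tau\ge\tau_0$, $0<r<R_0$ and $V\in\mathcal D_r$,

$$\|\varpi e^\varphi V\|+\tau^{1+s}\big\||x|^{2s}e^\varphi V\big\|_\partial\le C\|e^\varphi\mathcal LV\|.$$

*Proof.* The parameters are chosen in the order $b,K,R_0,\tau_0$. Until $b$ and $K$ are fixed in Step 3, constants do not depend on them.

Put $v=e^\varphi V\in\mathcal D_r$. Then $e^\varphi\mathcal LV=Sv-\mathcal Av$, where

$$S=\mathcal L+|D\varphi|^2,\qquad \mathcal A=2D\varphi\cdot D+\mathcal L\varphi.$$

Write $\mathcal J=\|e^\varphi\mathcal LV\|^2$.

*Step 1: the commutator inequality.* The function $v$ may be singular along $\partial\Omega$, so we use a one-sided domain variation.

In Cartesian coordinates, $D\varphi$ is the vector field $|X|^2\nabla\varphi$. Cut it off outside a neighbourhood of $\operatorname{supp}v$, and let $\Psi_\epsilon(X)=X+\epsilon|X|^2\nabla\varphi$. The $t$-component of the field is $t$ times a smooth function. So for small $\epsilon>0$, the map $\Psi_\epsilon$ is a diffeomorphism of the half-space that changes $\mu$ by a smooth factor.

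On $t=0$, near the support of $v$, differentiation gives

$$\Psi_\epsilon(x)=(1-\theta)x+\epsilon\tau|x|^{1+\eta}e_n,\qquad \epsilon\tau/2\le\theta=\theta(x)\le2\epsilon\tau.$$

In a boundary chart we have $\gamma(0)\le0$. If $x\in\overline\Omega$ and $2C_0R_0^{\eta_0-\eta}\le1$, then (2) gives

$$\gamma((1-\theta)x')\le(1-\theta)x_n+C_0\theta|x|^{1+\eta_0}\le(1-\theta)x_n+\epsilon\tau|x|^{1+\eta}.$$

Thus $\Psi_\epsilon(x)\in\overline\Omega$, and $v_\epsilon=v\circ\Psi_\epsilon^{-1}$ belongs to $\mathcal H$. This is also clear when $\overline B_{R_0}\subset\Omega$. By convexity,

$$\int|Dv_\epsilon|^2-\int|Dv|^2\ge2\int Dv\cdot D(v_\epsilon-v)=-2\int(\mathcal Lv)(v_\epsilon-v).$$

Divide by $\epsilon$ and let $\epsilon\downarrow0$. On the left, change variables. On the right, use $(v_\epsilon-v)/\epsilon\to-D\varphi\cdot Dv$ in $L^2(m)$. Both steps need only $v\in H^1$. We obtain

$$-2\int(\mathcal Lv)\,D\varphi\cdot Dv\ge\int\Big(2D^2\varphi(Dv,Dv)-(\mathcal L\varphi)|Dv|^2\Big).$$

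Integration by parts also gives

$$-\int(\mathcal Lv)(\mathcal L\varphi)v=\int\Big((\mathcal L\varphi)|Dv|^2-\tfrac12(\mathcal L^2\varphi)v^2\Big),$$

$$-\int|D\varphi|^2v\,\mathcal Av=2\int D^2\varphi(D\varphi,D\varphi)v^2.$$

Adding these three relations yields

$$\mathcal J\ge\|Sv\|^2+\|\mathcal Av\|^2+\int\Big(4D^2\varphi(Dv,Dv)+4D^2\varphi(D\varphi,D\varphi)v^2-(\mathcal L^2\varphi)v^2\Big).\tag{12}$$

*Step 2: derivatives of the weight.* We have $F'=\ell/F$, $F''=b^2/F^3$ and $F''\ell^2\le\sigma$. Direct computation gives

$$D^2\varphi=K\eta^2\sigma\,d\rho^2+F''d\ell^2+O(\sigma),$$

$$|D\ell|^2=\sigma^2-(1-\eta^2)\ell^2,\qquad \mathcal L\ell=a\sigma^2/\ell+c_2\ell,$$

where $c_2$ is a constant. Using $Dz\cdot D\omega_n=-z\omega_n$, we also get

$$D\ell\cdot Dv=\sigma(1-z^2)v_z+O(\ell|Dv|),\qquad D\ell\cdot D\varphi=\sigma^2\ell/F+O(\tau\ell).$$

For an even function $H$, put $\mathcal BH=H''+aH'/\ell$. The chain rule gives

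$$\mathcal L[H(\ell)]=\sigma^2\mathcal BH+\mathcal E_0H,\qquad \mathcal L[\sigma^2H(\ell)]=\sigma^4\mathcal BH+\sigma^2\mathcal E_1H.$$

Here $\mathcal E_0H$ is a fixed linear combination of $\ell H'$ and $\ell^2H''$, and $\mathcal E_1H$ is a fixed linear combination of these and $H$. Therefore

$$\mathcal L^2F=\sigma^4\mathcal B^2F+\sigma^2(\mathcal E_1\mathcal B+\mathcal B\mathcal E_0)F+\mathcal E_0^2F.$$

As a function of $(b,\ell)\ne0$, $F$ is smooth, even in $\ell$, and homogeneous of degree one. The operators $\mathcal B,\mathcal E_0,\mathcal E_1$ preserve smoothness and evenness. The operator $\mathcal B$ lowers the degree by two, and the $\mathcal E_j$ preserve it. Also $\mathcal E_0F$ and $\mathcal E_0^2F$ are $O(\ell)$. For $\tau\ge K$ it follows that

$$|\mathcal L\varphi+(n-2s)\tau|\le C\sigma\tau,\qquad |\mathcal L^2\varphi|\le C\sigma^4F^{-3}+C\sigma\tau^2.\tag{13}$$

Define

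$$I_0=\int\sigma\tau^2v^2,\qquad I=I_0+\int\sigma|Dv|^2,\qquad \mathcal T=\frac{b^2}{F^3}\Big(\sigma^2(1-z^2)^2v_z^2+\sigma^4\frac{\ell^2}{F^2}v^2\Big).$$

Substituting these computations in (12) gives

$$\mathcal J\ge\|Sv\|^2+\|\mathcal Av\|^2+K\eta^2I_0+2\int\mathcal T-CI-C\int\sigma^4F^{-3}v^2.\tag{14}$$

Moreover, $\int\sigma vSv=\int\big(-\sigma|Dv|^2+(\tfrac12\mathcal L\sigma+\sigma|D\varphi|^2)v^2\big)$. Since $\sigma\le\tau$, this implies

$$I\le CI_0+\tau^{-1}\|Sv\|^2.\tag{15}$$

*Step 3: absorbing the last term in (14).* We consider three regions.

- Where $\sigma\le\tau^{2/3}$, we have $\sigma^4F^{-3}\le\sigma\tau^2$.
- Where $\ell\ge\sqrt b$, we have $b^2\ell^2/F^2\ge b/2$. Hence $\sigma^4F^{-3}v^2\le2\mathcal T/b$.
- The remaining region is $\sigma>\tau^{2/3}$, $z<\delta:=\sqrt b/\sigma$.

In the third region $\delta\le1/4$, provided $\tau_0$ is large. For $z\le2\delta$ we have $b\le F\le3b$, and so

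$$\mathcal T\ge cb^{-2}\sigma^4\big(\delta^2v_z^2+\mathbf 1_{\{z\ge\delta\}}v^2\big).$$

For almost every fixed $(\rho,\omega')$, inequality (9) gives

$$b^{-2}\sigma^4\delta^{2-2s}\sup_{0\le z\le\delta}v^2\le C\int_0^{2\delta}\mathcal T\,z^a\,dz.\tag{16}$$

Thus $\int_0^\delta\sigma^4F^{-3}v^2z^a\,dz\le Cb^{-1}\int_0^{2\delta}\mathcal Tz^a\,dz$. Altogether,

$$\int\sigma^4F^{-3}v^2\le I_0+Cb^{-1}\int\mathcal T.$$

Now fix $b$ large, then $K$ large, then $R_0$ small, and finally $\tau_0$ large. From (14) and (15),

$$I+\int\mathcal T+\|\mathcal Av\|^2\le C\mathcal J.\tag{17}$$

In particular, $\int|X|^\eta v^2\le C\mathcal J$.

*Step 4: the trace.* Recall that $\sigma=\tau|x|^\eta$ on $t=0$, and that $\eta\le s$.

Where $\sigma>\tau^{2/3}$, inequality (16) controls the squared trace with weight $c\sigma^{2+2s}\ge c\tau^{2+2s}|x|^{4s}$.

Where $\sigma\le\tau^{2/3}$, apply (9) with $\delta=1/\tau$. Then $I$ controls the squared trace with weight $c\sigma\tau^{2s}$. In this region $\sigma\ge\sigma^4\tau^{-2}\ge\tau^2|x|^{4s}$.

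So (17) gives $\tau^{2+2s}\||x|^{2s}v\|_\partial^2\le C\mathcal J$.

*Step 5: the innermost annulus.* By (11) and (13),

$$\big\|\mathcal Av-2\tau\big(v_\rho-(\tfrac n2-s)v\big)\big\|^2\le C\tau I.$$

Together with (17), this gives

$$\int\big|\partial_\rho\big(e^{-(n/2-s)\rho}v\big)\big|^2z^a\,d\rho\,d\omega\le C\mathcal J.$$

The function $v$ vanishes for $|X|<r$. Poincaré's inequality on a $\rho$-interval of length $\log16$ therefore gives $\int_{|X|\le16r}v^2\le C\mathcal J$. ∎

## 5. Proof of Theorem 4

Normalize $\|u\|_{L^2}=1$. Testing (1) with $u-f$ gives $\|u\|_{H^s}\le C$.

Let $U$ be the Caffarelli–Silvestre extension of $u$ [CS]. It is real analytic for $t>0$ and satisfies $\|U(\cdot,t)\|_{L^2}\le\|u\|_{L^2}$ and $\int|\nabla U|^2d\mu\le C$. For a constant $d_s>0$,

$$\int\nabla U\cdot\nabla\Phi\,d\mu+d_s\int_\Omega qu\,\Phi(x,0)\,dx=0,\qquad\Phi\in\mathcal H.\tag{18}$$

For $x\in\overline\Omega$, let $B_R^+(x)$ be the half-ball centred at $(x,0)$. Set

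$$H(x,R)=\int_{B_R^+(x)}U^2d\mu,\qquad \bar H(x,R)=R^{-(n+2-2s)}H(x,R).$$

*Step 1: preliminary bounds.* For $2R\le R_0$,

$$R^{2s-n}\int_{B_R^+(x)}|\nabla U|^2d\mu+\sup_{B_R^+(x)}U^2\le C\bar H(x,2R).\tag{19}$$

This is the usual Caccioppoli–Moser argument, and the mixed boundary condition does not affect it. Rescale to $R=1$ and put $U_T=\min(|U|,T)$. For $j\ge1$ and a cutoff $\chi$, the function $\chi^2UU_T^{2j-2}$ belongs to $\mathcal H$. Test (18) with it, and absorb the boundary term by (9) in the variable $t$, with $\delta=cj^{-1/s}$. This gives

$$\int|\nabla(\chi UU_T^{j-1})|^2d\mu\le Cj^{2/s}\int(\chi^2+|\nabla\chi|^2)U^2U_T^{2j-2}d\mu.$$

The case $j=1$ is the gradient bound. After even reflection, iteration with the Sobolev inequality for the $A_2$ weight $|t|^a$ [FKS] gives the supremum bound.

Next, uniformly in $x\in\overline\Omega$,

$$H(x,R_0/8)-H(x,R_0/16)\ge c.\tag{20}$$

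Indeed, the functions supported in $\overline\Omega\cup\overline{W_1}$ with $\|u\|_{L^2}=1$ and $\|u\|_{H^s}\le C$ form a compact subset of $L^2$. The left side of (20) is continuous in $(u,x)$. It is positive because $U$ is analytic and nonzero.

*Step 2: adding the potential to the Carleman estimate.* Centre the coordinates at a point of $\overline\Omega$, and let $r\le R_0/64$. Choose radial cutoffs $\chi,\tilde\chi$ with values in $[0,1]$ and uniformly bounded first and second $\rho$-derivatives, such that:

- $\chi=1$ on $\{4r\le|X|\le R_0/4\}$, and $\operatorname{supp}\chi\subset\{3r\le|X|\le R_0/3\}$;
- $\tilde\chi=1$ on $\operatorname{supp}\chi$, and $\operatorname{supp}\tilde\chi\subset\{2r\le|X|\le R_0/2\}$.

Put

$$V=\chi U\in\mathcal H_r,\qquad G=2D\chi\cdot DU+U\mathcal L\chi,\qquad B=\||x|^{2s}e^\varphi V\|_\partial.$$

By the Lax–Milgram theorem there is $Z\in\mathcal H_r$ with

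$$\int\big(DZ\cdot D\Phi+5\tau^2Z\Phi\big)\,dm=-d_s\int|x|^{2s}qV\Phi\,dm',\qquad\Phi\in\mathcal H_r.$$

Test with $e^{2\varphi}Z$ and write $\zeta=e^\varphi Z$. This gives

$$\int\big(|D\zeta|^2+(5\tau^2-|D\varphi|^2)\zeta^2\big)\le CB\|\zeta\|_\partial.$$

By (9), $\tau^s\|\zeta\|_\partial\le C(\|D\zeta\|+\tau\|\zeta\|)$. Hence

$$\|D\zeta\|+\tau\|\zeta\|+\tau^s\|\zeta\|_\partial\le C\tau^{-s}B.\tag{21}$$

By (10) and (18), the boundary terms for $V$ and $\tilde\chi Z$ cancel. So $V-\tilde\chi Z\in\mathcal D_r$, and

$$\mathcal L(V-\tilde\chi Z)=G-5\tau^2\tilde\chi Z-2D\tilde\chi\cdot DZ-Z\mathcal L\tilde\chi.$$

Proposition 8, inequality (21) and the triangle inequality give

$$\|\varpi e^\varphi V\|+\tau^{1+s}B\le C\|e^\varphi G\|+C\tau^{1-s}B.$$

For every $s>0$, the last term is absorbed when $\tau$ is large. Thus

$$\|\varpi e^\varphi V\|^2\le C\|e^\varphi G\|^2.\tag{22}$$

*Step 3: doubling for $U$.* We omit the centre from the notation. By (11), the outer part of $G$ contributes at most $Ce^{\tau/5}(R_0/4)^{-2\tau}$ to (22). By (20), the part of the left side with weight $|X|^\eta$ is at least $ce^{-\tau/5}(R_0/8)^{-2\tau}$. Since $4>e^{2/5}$, we can fix $\tau$ so large that the outer contribution is absorbed.

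With this fixed $\tau$, we have $e^\varphi\asymp r^{-\tau}$ on $3r\le|X|\le16r$. What remains of (22), together with (19), gives $H(16r)-H(4r)\le CH(8r)$. Hence

$$\bar H(x,2R)\le C\bar H(x,R),\qquad x\in\overline\Omega,\quad R\le R_0/8.\tag{23}$$

*Step 4: passing to the trace.* Let $r_0=R_0/64$. We claim that

$$\bar H(x,r)\le C\bar u(x,r)^2,\qquad x\in\overline\Omega,\quad r\le r_0.\tag{24}$$

Since $\Omega$ is Lipschitz, $\Omega\cap B_r(x)$ contains a ball $B_{4cr}(y)$. By (23), $H(x,r)\le H(y,2r)\le CH(y,cr)$. So it suffices to prove (24) when $B_{4r}(x)\subset\Omega$.

Suppose this fails. Rescaling gives solutions $U_j$ on $B_4^+$, with potentials bounded by $M$, such that $\int_{B_1^+}U_j^2d\mu=1$ and the traces tend to zero in $L^2(B_1)$. By (19) and (23), the $U_j$ are bounded in $L^\infty(B_2^+)$ and in $H^1(B_2^+,\mu)$. A subsequence converges weakly in $H^1$ and strongly in $L^2(B_1^+,\mu)$.

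The limit is a nonzero bounded weak solution of $\nabla\cdot t^a\nabla U_\infty=0$ in $B_1^+$. Its trace and its conormal derivative both vanish on $B_1$. By weak unique continuation [R1, Proposition 2.2], every such solution is zero. This contradiction proves (24).

*Step 5: conclusion.* Iterating (23) and using (24) gives, for some $\nu$,

$$\bar H(x,R)\le C(R/r)^{2\nu}\bar u(x,r)^2,\qquad r\le R\le R_0/4.$$

With (20), this proves the first inequality in (4). With (19), it proves (3) for $|y-x|\le R_0/16$. For the other $y$, use the first inequality in (4) and the bound $\|u\|_{L^\infty(\Omega)}\le C$, which follows from (19).

Finally, apply the trace inequality $\|\Phi(\cdot,0)\|_{\dot H^s}\le C\|\nabla\Phi\|_{L^2(\mu)}$ to $\chi_{x,r}U$, cut off at $t\asymp r$. By (19), (23) and (24), this gives the second inequality in (4). ∎

## 6. The upper bounds

Put $\psi_r(y)=r^{-n}(1+|y|/r)^{-2n}$. Its $L^1$ norm is finite and independent of $r$.

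**Proposition 9.** Let $x\in\overline\Omega$, $r\le r_0$ and $kr\ge L_0$. There is a probability density $\pi_x\le Cr^{-n}$ on $\Omega\cap B_{2r}(x)$ such that

$$\Big|\int h\pi_x\Big|\le C(kr)^{-s}(\psi_r*h^2)(x)^{1/2}+e^{Ck}\varepsilon_k.\tag{25}$$

*Proof.* Since $\|u_2\|_{L^2}\ge\|f\|_{L^2}=1$, Theorem 4 applies to $u=u_2$. Write $\bar u=\bar u(x,r)$ and define

$$\pi_x=\chi_{x,r}u^2\Big/\int\chi_{x,r}u^2.$$

The denominator is at least $r^n\bar u^2$. So $\pi_x\le Cr^{-n}$ by (3).

The function $w=u_1-u_2\in\widetilde H^s(\Omega)$ solves $((-\Delta)^s+q_1)w=-hu$ in $\Omega$. Apply Lemma 7 with $\nu'=\nu+n$ and $\phi=\chi_{x,r}u\in\widetilde H^s(\Omega)$. By (3) and (4),

$$\|\beta hu\|_{L^2}\le Cr^{n/2}\bar u\,(\psi_r*h^2)(x)^{1/2},\qquad \|\phi\|_{\dot H^s}+r^{-s}\|\phi\|_{L^2}\le Cr^{n/2-s}\bar u.$$

Divide (7) by $\int\chi_{x,r}u^2$. In the first term, the factors $\bar u$ cancel. In the data term, the remaining factor is

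$$Cr^{-n/2-s}/\bar u\le Cr^{-n/2-s-\nu}\le e^{Ck}.$$

This proves (25). ∎

**Proof of Theorem 1.** For almost every $x\in\Omega$,

$$|h(x)|\le Cr^{-n}\int_{\Omega\cap B_{2r}(x)}|h(x)-h(y)|\,dy+\Big|\int h\pi_x\Big|.$$

Insert (25) and take $L^p$ norms. Minkowski's inequality, and Young's convolution inequality in $L^{p/2}$, give

$$\|h\|_p\le C\operatorname{osc}_p(h,2r)+C(kr)^{-s}\|h\|_p+e^{Ck}\varepsilon_k.$$

Choose $r=L/k$, with $L\ge L_0$ so large that $CL^{-s}\le\frac12$. This is allowed for $k\ge L/r_0$. ∎

**Proof of Theorem 2(a).** Extend $h$ to $\mathbb R^n$ by Stein's extension operator. If $\alpha\le1$, then $\operatorname{osc}_p(h,r)\le Cr^\alpha$. If $\alpha>1$, interpolation of the first derivatives gives

$$\operatorname{osc}_p(h,r)\le C\|h\|_p^{1-1/\alpha}\big(r^\alpha\|h\|_Y\big)^{1/\alpha}.$$

In both cases, Theorem 1 and Young's inequality yield

$$\|h\|_p\le Ck^{-\alpha}+e^{Ck}\varepsilon,\qquad k\ge k_0.$$

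Take $k=\lfloor|\log\varepsilon|/(2C)\rfloor$. If this is smaller than $k_0$, the assertion follows from the a priori bound. ∎

**Proof of Theorem 3(a).** Take a cell on which the essential supremum of $|h|$ equals $\|h\|_\infty$. Rescale it by $N^{1/n}$, and use the equivalence of norms on polynomials of degree at most $d$. This shows that the cell contains a ball $B_{2r}(x)$, with $r=cN^{-1/n}\le r_0$, on which $h$ has one sign and $|h|\ge c\|h\|_\infty$. By (25),

$$c\|h\|_\infty\le C(kr)^{-s}\|h\|_\infty+e^{Ck}\varepsilon_k.$$

For $k=\lceil C_1N^{1/n}\rceil$ with $C_1$ large, the first term on the right is absorbed. ∎

**Proof of the upper bound in Theorem 5.** Normalize $\|v\|_{H^s}=1$. For $g\in L^2(\Omega)$, let $w\in\widetilde H^s(\Omega)$ solve $((-\Delta)^s+q)w=g$. Testing the two equations gives

$$\int_\Omega gu_f=-\langle(-\Delta)^sw,f\rangle,\qquad f\in\widetilde H^s(W_2).$$

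Lemma 7, with $\nu'=0$ and $r=1$, gives

$$\Big|\int gv\Big|\le C\|w\|_{H^s}\le Ck^{-s}\|g\|_{L^2}+e^{Ck}\|(-\Delta)^sw\|_{H^{-s}(W_2)}.$$

The right side is the support function, evaluated at $g$, of the closed convex set

$$\{u_f|_\Omega+v':\ \|f\|_{H^s}\le e^{Ck},\ \|v'\|_{L^2}\le Ck^{-s}\}\subset L^2(\Omega).$$

By the Hahn–Banach theorem, $v$ belongs to this set. Take $k=\lceil C'\epsilon^{-1/s}\rceil$ with $C'$ large. ∎

## 7. The lower bounds

After a translation and a dilation, which change only constants, assume $\overline B_1\subset\Omega$. For potentials small in $L^\infty$, problem (1) is coercive and $\|u\|_{H^s}\le C\|f\|_{H^s}$. If $u_j$ is the solution with potential $q_j$ and datum $f_j\in H^s(\mathbb R^n)$, the weak formulation gives

$$\langle(\Lambda_{q_1}-\Lambda_{q_2})f_1,f_2\rangle=\int(q_1-q_2)u_1u_2.\tag{26}$$

We use Riesz's Poisson and Green formulas for the ball; see [Bu]. If $v\in H^s(\mathbb R^n)$ is $s$-harmonic in $B_1$, then

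$$v(x)=c\int_{|y|>1}\Big(\frac{1-|x|^2}{|y|^2-1}\Big)^s\frac{v(y)}{|x-y|^n}\,dy,\qquad x\in B_1.$$

By Cauchy–Schwarz and the fractional Hardy inequality of order $s/2<1/2$,

$$\int_{|y|>1}|v(y)|\,(|y|^2-1)^{-s}|y|^{-n}dy\le C\|v\|_{H^s}.$$

This also justifies the formula for $H^s$ data, by density. Replacing $|x|^2$ by $x\cdot x$ and $|x-y|^2$ by $(x-y)\cdot(x-y)$, we conclude:

$$v\text{ extends holomorphically to }\{x\in\mathbb C^n:|x|<\tfrac13\},\text{ with }|v|\le C\|v\|_{H^s}.\tag{27}$$

In particular, on $B_{1/8}$ its Taylor polynomial of degree $j$ has error at most $C2^{-j}\|v\|_{H^s}$. The same holds for a product of two such functions.

After a linear substitution in the usual formula, the Green function of $B_1$ is

$$G(x,y)=cP^s\int_0^1\theta^{s-1}\big((x-y)\cdot(x-y)+\theta P\big)^{-n/2}d\theta,\qquad P=(1-x\cdot x)(1-y\cdot y).\tag{28}$$

**Proof of Theorem 3(b).** For large $N$, the cells meeting $B_{1/16}$ lie in $B_{1/8}$, and there are at least $cN$ of them. Take $j=\lfloor c'N^{1/n}\rfloor$ with $c'$ small. By dimension counting, there is a piecewise constant $h$ supported on these cells, with $\|h\|_\infty=1$, that is orthogonal to all polynomials of degree at most $j$.

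Let $\|f_i\|_{H^s}\le1$, and let $v_i$ solve (1) with $q=0$ and datum $f_i$. By (26) and (27), uniformly in $f_1,f_2$,

$$\langle(\Lambda_{th}-\Lambda_0)f_1,f_2\rangle=t\int hv_1v_2+O(t^2)=O(t2^{-j}+t^2).$$

Take $q=th$ with $0<t\le2^{-j}$. ∎

**Proof of sharpness in Theorem 5.** Let $q=0$. Take $Cj^n$ disjoint translates in $B_{1/8}$ of a smooth bump of diameter $c/j$. Some linear combination $v$ of them has $\|v\|_{L^2}=1$ and is orthogonal to all polynomials of degree at most $j$. Then $\|v\|_{H^s}\le Cj^s$, and $|\int u_fv|\le C2^{-j}\|f\|_{H^s}$ by (27).

For $\epsilon=c'j^{-s}$ with $c'$ small, the required approximation forces $\int u_fv\ge\frac12$. Hence $\|f\|_{H^s}\ge c2^j$. For large $j$, this is at least $\exp(c\epsilon^{-1/s})\|v\|_{H^s}$. ∎

**Proof of Theorem 2(b).** Let $\delta=1/(4\sqrt n)$ and $m=2\lceil\alpha\rceil+1$. On $(-\delta,\delta)^n$ write $x=(\delta\tanh\xi,x'')$ with $\xi\in\mathbb R$. Fix a nonzero $\chi\in C_c^\infty((-\delta,\delta)^{n-1})$; if $n=1$, take $\chi=1$. For large $\lambda$, set

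$$q(x)=c_3\lambda^{-\alpha}\cos(\lambda\xi)(\cosh\xi)^{-m}\chi(x''),$$

extended by zero. Since $\partial_{x_1}=\delta^{-1}\cosh^2\xi\,\partial_\xi$, we have $q\in C^{\lceil\alpha\rceil}(\mathbb R^n)$, and $\|q\|_{C^j}\le Cc_3\lambda^{j-\alpha}$ for $0\le j\le\lceil\alpha\rceil$. By interpolation, $\|2q\|_Y\le M$ if $c_3$ is small. Also $\|q\|_{L^p}\ge c\lambda^{-\alpha}$. It suffices to prove

$$\|\Lambda_q-\Lambda_{-q}\|_*\le e^{-\lambda/4},\tag{29}$$

and then take $\lambda=4|\log\epsilon|$.

*Only odd terms survive.* Let $u_\pm$ be the solutions with potentials $\pm q$ and data $f_\pm$, where $\|f_\pm\|_{H^s}\le1$. Let $v_\pm$ be $s$-harmonic in $B_1$ and equal to $u_\pm$ outside $B_1$. Then $\|v_\pm\|_{H^s}\le C$, and $u_\pm=\sum_{i\ge0}(\mp Gq)^iv_\pm$ in $L^2(B_1)$. By (26) and the symmetry of $G$,

$$\langle(\Lambda_q-\Lambda_{-q})f_+,f_-\rangle=2\sum_{i,j\ge0}(-1)^i\int v_+q(Gq)^{i+j}v_-=2\sum_{J\text{ odd}}\int v_+q(Gq)^{J-1}v_-.\tag{30}$$

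The $J$-th term is an integral over $J$ points $x^1,\dots,x^J$. Expand each cosine into exponentials. The term becomes $(c_3\delta\lambda^{-\alpha})^J$ times the average, over signs $\iota_j=\pm1$, of

$$\mathcal I=\int e^{i\lambda\sum_j\iota_j\xi_j}\;v_+(x^1)\,v_-(x^J)\prod_{j=1}^{J-1}G(x^j,x^{j+1})\prod_{j=1}^J\frac{\chi(x''_j)\,d\xi_j\,dx_j''}{(\cosh\xi_j)^{m+2}}.$$

Since $J$ is odd, $\sum_j\iota_j\ne0$.

*A common complex shift.* For $|\zeta|<1/3$, define $\mathcal I(\zeta)$ by replacing every $\xi_j$ in the integrand by $\xi_j+\zeta$. Write $x_\zeta=(\delta\tanh(\xi+\zeta),x'')$. For these $\zeta$,

$$|\tanh(\xi+\zeta)|\le1,\qquad |\cosh(\xi+\zeta)|\asymp\cosh\xi,\qquad |\arg\cosh(\xi+\zeta)|\le\tfrac13.$$

Thus $|x_\zeta|\le1/4$. So (27) applies, and $\operatorname{Re}P\ge1/2$ in (28). Moreover,

$$\tanh(\xi+\zeta)-\tanh(\xi'+\zeta)=\frac{\sinh(\xi-\xi')}{\cosh(\xi+\zeta)\cosh(\xi'+\zeta)}.$$

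The square of this quantity has argument at most $4/3<\pi/2$ in modulus. Hence $\operatorname{Re}\,(x_\zeta-y_\zeta)\cdot(x_\zeta-y_\zeta)\ge c|x-y|^2$. It follows that $G(x_\zeta,y_\zeta)$ is holomorphic in $\zeta$ for $x\ne y$, and

$$|G(x_\zeta,y_\zeta)|\le C\int_0^1\theta^{s-1}(|x-y|^2+\theta)^{-n/2}d\theta.$$

The integral of the right side over $|x-y|\le1$ is at most $C\int_0^1\theta^{s-1}(1+|\log\theta|)\,d\theta<\infty$.

Therefore $\mathcal I(\zeta)$ is holomorphic, and

$$|\mathcal I(\zeta)|\le C^J\exp\Big(-\lambda\operatorname{Im}\zeta\sum_j\iota_j\Big).$$

For real $\zeta$, a change of variables gives $\mathcal I(\zeta)=\mathcal I$. So $\mathcal I(\zeta)$ is constant. Taking $\zeta=\pm i/4$, with the sign of $\sum_j\iota_j$, gives $|\mathcal I|\le C^Je^{-\lambda/4}$.

The series (30) is therefore bounded by $2e^{-\lambda/4}\sum_{J\ge1}(C\lambda^{-\alpha})^J$. For large $\lambda$ this proves (29). ∎
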